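\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\rt}{\rightarrow}
\newcommand{\xar}{\longrightarrow}
\newcommand{\ov}{\overline}
\newcommand{\sub}{\subseteq}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{s}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
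\newtheorem{example}[theorem]{Example}

\begin{document}

\title[The Eisenbud-Goto bound for reduction numbers]{The Eisenbud-Goto bound for reduction numbers,\\ defining equations and linear sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a nondegenerate projective variety of degree $e$ and codimension $c$. The Eisenbud-Goto conjecture, which bounds the regularity of its coordinate ring by $e-c$, is false. We prove that three of its consequences are true in all dimensions. In characteristic zero, or at least $e-c$, every reduction number of the coordinate ring is at most $e-c$, and every hypersurface of degree at least $e-c+1$ through a general zero-dimensional linear section of $X$ lifts to a hypersurface through $X$. In every characteristic the hypersurfaces of degree $e-c+1$ through $X$ cut out $X$ as a set, and as a scheme away from its singular points.
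\end{abstract}
\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field and let $X \sub \PP^N_k$ be a nondegenerate variety of degree $e$ and codimension $c \geq 1$. More generally, $X$ may be reduced, equidimensional and connected in codimension one. Let $A$ be its homogeneous coordinate ring and set $d = \dim A$. Eisenbud and Goto \cite{EG} conjectured that
\[
\reg A \leq e-c .
\]
This holds for curves \cite{GLP}, \cite{Gi} and for smooth surfaces in characteristic zero \cite{La}. McCullough and Peeva \cite{MP} showed that it fails in general, and Han and Kwak \cite{HK} showed that it fails for singular surfaces. The counterexamples leave undecided some basic consequences of the conjecture.

The first concerns reduction numbers. If $J$ is generated by a linear system of parameters of $A$, then the \emph{reduction number} $r_J(A)$ is the top degree of $A/JA$. It is at most $\reg A$, cf.\ \cite{Tr}. So one asks whether
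\[
r_J(A) \leq e-c .
\]
Vasconcelos \cite{Va} proved $r_J(A) \leq e-1$ in characteristic zero. Hoa and St\"uckrad \cite{HS} proved the bound $e-c$ for the reduction number of a simplicial toric ring.

The second concerns equations. Noma \cite{No1} studied the following two questions. Is $X$ cut out by hypersurfaces of degree $e-c+1$? Does every line not contained in $X$ meet $X$ in length at most $e-c+1$? For smooth $X$, cones over $X$ give equations of degree $e$ \cite{Mu}, and Noma \cite{No2} proved in characteristic zero that the twisted ideal sheaf $\Ic_X(e-c+1)$ is semiample. As far as we know, neither the bound on $r_J(A)$ nor the global generation of this sheaf for smooth $X$ was known in general. We prove both.

\medskip
\noindent\textbf{Technique:}
Puthenpurakal \cite{Pu} studies the Rees module of an ideal by embedding it in $M[t]$, a module without low local cohomology. He then works with the cokernel $L^I(M)$, which is not finitely generated but behaves well modulo superficial elements. We make a similar construction over a Noether normalization $P = k[x_1,\ldots,x_d] \sub A$. Set $W = P + PA_1$. In characteristic $p$ the role of $M[t]$ is played by a graded big Cohen-Macaulay algebra $B$ containing $A$, and we study $L = B/W$. This module has three useful features.
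\begin{enumerate}[\rm 1.]
\item
Its local cohomology vanishes below $d$. It is a free $P$-module with basis in positive degrees.
\item
It contains $S = A/W$, a finite module of rank $e-c-1$.
\item
The inclusion $S \sub L$ stays injective on passing to a finite linear section of $X$ which avoids the singular locus.
\end{enumerate}
It follows, in every characteristic, that $W$ is a direct summand of $A$ and that $S$ has many homomorphisms to $P$ of degree $-1$. Each linear form then induces an endomorphism of $S$, and we can perturb this endomorphism freely. The Cayley-Hamilton theorem turns each perturbation into equations of $X$ of degree $e-c+1$.

\medskip
\noindent\textbf{Applications:}

\noindent\textbf{I.} The Eisenbud-Goto bound holds for all reduction numbers.

\noindent\textbf{Theorem \ref{red}.}
\textit{If $\chr k = 0$ or $\chr k \geq e-c$, then $r_J(A) \leq e-c$ for every linear system of parameters $J$.}

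\noindent As a consequence every finite linear section of $X$ is $(e-c+1)$-regular, whatever the singularities of $X$; see \ref{finite}.

\noindent\textbf{II.} The next result needs no hypothesis on the characteristic.

\noindent\textbf{Theorem \ref{gg}.}
\textit{The sheaf $\Ic_X(e-c+1)$ is generated by its global sections at every point of $\PP^N$ which is not a singular point of $X$.}

\noindent Thus a smooth variety is the scheme-theoretic intersection of hypersurfaces of degree $e-c+1$. Any $X$ is their set-theoretic intersection, and the question on lines has a positive answer; see \ref{lines}.

\noindent\textbf{III.} The regularity bound itself holds once $A$ is cut down to dimension one, without saturating.

\noindent\textbf{Theorem \ref{lift}.}
\textit{Assume $\chr k = 0$ or $\chr k \geq e-c$. If the linear forms $x_2,\ldots,x_d$ are general, then $\reg A/(x_2,\ldots,x_d)A \leq e-c$.}

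\noindent For $d = 2$ this is the theorem on curves mentioned above. The statement becomes false with one linear form fewer; see \ref{limits}. When $0 < \chr k < e-c$ we do not settle \textbf{I} and \textbf{III}; our proofs then give only the weaker statements \ref{power} and \ref{key}.

Several ingredients have precedents. Bounding reduction numbers by the Cayley-Hamilton theorem is due to Vasconcelos \cite{Va}, and Rossi \cite{Ro} uses a related determinant trick. The splitting of $W$ is close to Smith's results on tight closure in low degrees \cite{Sm}. Our perturbations are the state feedbacks of linear control theory \cite{Wo}.

The paper is arranged as follows. Section one fixes notation and states the results that we quote. In section two we construct $L$ and deduce the splitting. Section three produces the equations and proves \textbf{I}. Section four contains a lemma on matrix pencils, which is used in section five to prove \textbf{II} and \textbf{III}. Section six shows that the results are sharp.

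\section{Preliminaries}

\begin{s}\label{setup}\textbf{Setup:}
Throughout, $k$ is algebraically closed and $T$ is the coordinate ring of $\PP^N_k$. The closed subscheme $X \sub \PP^N$ is reduced, equidimensional of dimension $n \geq 1$, and not contained in a hyperplane. It is connected in codimension one: the graph on its components, in which two components are joined if they meet in dimension $n-1$, is connected. Set
\[
A = T/I_X, \quad d = n+1, \quad c = N-n \geq 1, \quad e = \deg X, \quad s = e-c-1 .
\]
Let $\rho \colon T \rt A$ be the natural map. A map of graded modules has \emph{degree} $j$ if it raises degrees by $j$.
\end{s}

\begin{s}\label{noether}\textbf{Noether normalization:}
Let $x_1,\ldots,x_d \in T_1$ be a system of parameters of $A$. Set $P = k[x_1,\ldots,x_d]$, $\m = P_+$ and $J = \m T$. As $A$ is reduced and equidimensional, it is a finite torsion-free $P$-module of rank $e$. Complete $x_1,\ldots,x_d$ to a basis of $T_1$ by $u_1,\ldots,u_c$, and let $V$ be the $k$-span of the $u_j$. We use the free $P$-modules
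\[
W = P \oplus Pu_1 \oplus \cdots \oplus Pu_c \ \sub \ Q = \bigoplus_{|\alpha| \leq 2} Pu^{\alpha} \ \sub \ T .
\]
Notice that $Q_2 = T_2$ and that $W_i \sub J$ for $i \geq 2$.
\end{s}

\begin{s}\label{sections}\textbf{Linear sections:}
Let $\Pi \sub \PP^N$ be a linear space of dimension $c$ such that the scheme $Z = X \cap \Pi$ is finite. Choose linear forms $x_2,\ldots,x_d$ defining $\Pi$, and a linear form $x_1$ vanishing at no point of $Z$. They form a system of parameters of $A$. Whenever $\Pi$ is given we use this system in \ref{noether}. For a $P$-module $M$ set
\[
\ov{M} = M/(x_1-1,x_2,\ldots,x_d)M ,
\]
and use a bar for induced maps as well. Then $\ov{T} = k[u] = k[u_1,\ldots,u_c]$, and $\ov{A} = k[u]/I_Z$ is the affine coordinate ring of $Z$. Also $\ov{W} = k[u]_{\leq 1}$ and $\ov{Q} = k[u]_{\leq 2}$.

Suppose $X$ is smooth at the points of $Z$. Then the localization of $A$ at the maximal ideal $(x_1-1,x_2,\ldots,x_d)$ of $P$ is maximal Cohen-Macaulay, hence free. In particular $\dim_k \ov{A} = e$.

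We call $\Pi$ \emph{admissible} if $Z$ is finite, $X$ is smooth at the points of $Z$, and all Zariski tangent spaces of $Z$ have dimension at most one. A general $\Pi$ meets $X$ transversally, so it is admissible. If $\Pi$ is admissible, then a general $\ell \in V$ separates the points and the tangent vectors of $Z$. So $\ov{A}$ is generated by $\ell$ as a $k$-algebra.
\end{s}

\begin{lemma}\label{bertini}
Let $y$ be a smooth point of $X$. A general linear space $\Pi$ of dimension $c$ through $y$ is admissible and meets $X$ transversally at $y$.
\end{lemma}
\begin{proof}
Let $\mathcal{G}$ be the Grassmannian of such spaces. Transversality at $y$ is a nonempty open condition on $\mathcal{G}$. For $y' \in X \setminus \{y\}$, the spaces through $y'$ form an irreducible subvariety $\mathcal{G}_{y'}$ of codimension $n$. So the pairs $(\Pi,y')$ with $y' \in \Pi \cap X \setminus \{y\}$ form a variety of dimension $\dim \mathcal{G}$. Hence a general $\Pi$ meets $X$ in a finite set.

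The pairs with $y'$ singular on $X$ form a set of smaller dimension. Now let $y'$ be smooth. Since $n+c = N$, for general $\Pi \in \mathcal{G}_{y'}$ the intersection of the tangent spaces of $\Pi$ and $X$ at $y'$ lies in the tangent space of the line $yy'$. So the pairs for which this intersection has dimension at least two also form a set of dimension less than $\dim \mathcal{G}$. Neither set dominates $\mathcal{G}$.
\end{proof}

\begin{s}\label{plus}\textbf{Characteristic $p$:}
Assume $\chr k = p > 0$. Let $D$ be a standard graded domain over $k$ and let $0 \neq x \in D_1$. Let $F$ be the field of fractions of degree zero, so that $D \sub F[x]$. Let $F^{\rm alg}$ be an algebraic closure of $F$. The \emph{graded absolute integral closure} $D^{+}$ is the integral closure of $D$ in $F^{\rm alg}[x]$. It is $\mathbb{N}$-graded and $D^+_0 = k$. Every $\mathbb{N}$-graded domain which is an integral extension of $D$ embeds in $D^+$ as a graded $D$-algebra. We quote two theorems.
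\begin{enumerate}[\rm (a)]
\item
(Hochster and Huneke \cite[Theorem 5.15]{HH}.) Every homogeneous system of parameters of $D$ is a regular sequence on $D^+$. In particular $H^i_{D_+}(D^+) = 0$ for $i < \dim D$.
\item
(Hochster \cite{Ho}.) A regular local ring of characteristic $p$ is a direct summand of each of its module-finite extension rings. In particular its ideals are contracted from every integral extension.
\end{enumerate}

Let $\p \neq D_+$ be a homogeneous prime of $D$. Then there is a surjective map of graded $D$-algebras $D^+ \rt (D/\p)^+$. To see this choose a homogeneous prime $\mathfrak{P}$ of $D^+$ over $\p$ and embed $D^+/\mathfrak{P}$ in $(D/\p)^+$. A homogeneous element of $(D/\p)^+$ is a root of a homogeneous monic polynomial over $D/\p$. A homogeneous monic lift of this polynomial splits into linear factors over $D^+$. So the given element lies in $D^+/\mathfrak{P}$.
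\end{s}

\section{The module $L$}

In this section the setup is as in \ref{setup} and \ref{noether}.

\begin{lemma}\label{bigB}
Assume $\chr k > 0$. There is an $\mathbb{N}$-graded integral extension ring $B$ of $A$ with $B_0 = k$ and $H^i_{\m}(B) = 0$ for $i < d$.
\end{lemma}
\begin{proof}
Let $A^{(i)}$ be the coordinate rings of the components $X_i$ of $X$. Choose a spanning tree of the graph in \ref{setup} and orient its edges. For each edge $ij$ let $A^{(ij)}$ be the coordinate ring of an $(n-1)$-dimensional component of $X_i \cap X_j$. By \ref{plus} both $(A^{(i)})^+$ and $(A^{(j)})^+$ map onto $(A^{(ij)})^+$. Taking differences of these maps, define $B$ by
\[
0 \xar B \xar \bigoplus_i (A^{(i)})^+ \xar \bigoplus_{ij} (A^{(ij)})^+ \xar 0 .
\]
The last map is onto because the graph is a tree. The kernel $B$ is a graded ring, it contains $A$, and it is integral over $A$. Connectedness gives $B_0 = k$. By \ref{plus}(a) the local cohomology of the middle term vanishes below $d$, and that of the last term vanishes below $d-1$. The long exact sequence gives the result.
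\end{proof}

\begin{definition}
Assume $\chr k > 0$. Let $L$ be the cokernel of the $P$-linear map $W \rt A \sub B$.
\end{definition}

\begin{proposition}\label{propL}
Assume $\chr k > 0$.
\begin{enumerate}[\rm 1.]
\item
The sequence $0 \rt W \rt B \rt L \rt 0$ is split exact, and $L$ is a free $P$-module with a homogeneous basis in degrees $\geq 1$.
\item
Let $\Pi$ be as in \ref{sections}, with $X$ smooth at the points of $Z$. Then the inclusion $A/W \sub L$ induces an injective map $\ov{A/W} \rt \ov{L}$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. By Lemma \ref{bigB} we have $\Ext^i_P(k,B) = 0$ for $i < d$. The self-duality of the Koszul complex gives $\Tor_1^P(k,B) = 0$. As $B$ is bounded below, it is free, and any homogeneous lift of a basis of $B/\m B$ is a basis of $B$. Since $B_0 = k$ we have $(\m B)_1 = P_1$. Since $X$ is nondegenerate, $u_1,\ldots,u_c$ are independent in $B_1/P_1$. So $1,u_1,\ldots,u_c$ is part of a basis of $B$. The remaining basis elements have positive degree.

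2. The rings $A' = A/(x_1-1)A$ and $B' = B/(x_1-1)B$ are the degree zero parts of $A_{x_1}$ and $B_{x_1}$. So $B'$ is an integral extension of $A'$. The ideal $(x_2,\ldots,x_d)A'$ defines $Z$, and $A'$ is regular at each point of $Z$. By \ref{plus}(b) this ideal is contracted from $B'$. Thus $\ov{A} \rt \ov{B}$ is injective. Now factor out the image of $\ov{W}$ on both sides.
\end{proof}

The consequences that we need involve only finite modules. They pass to characteristic zero.

\begin{theorem}\label{split}
Let $k$ have any characteristic.
\begin{enumerate}[\rm 1.]
\item
There is a $P$-linear map $\omega \colon A \rt W$ of degree zero such that $\omega\rho$ is the identity on $W$. Thus $A = W \oplus S$, where $S = \ker \omega$ is torsion-free of rank $s$.
\item
Let $\Pi$ be as in \ref{sections}, with $X$ smooth at the points of $Z$. Then every linear functional on $\ov{S}$ is of the form $\ov{\varphi}$ for a $P$-linear map $\varphi \colon S \rt P$ of degree $-1$.
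\end{enumerate}
\end{theorem}
\begin{proof}
First let $\chr k > 0$. By Proposition \ref{propL}.1 there is a graded retraction $B \rt W$. Its restriction to $A$ proves 1. Identify $S$ with $A/W \sub L$. By Proposition \ref{propL}.2, a functional on the finite-dimensional space $\ov{S}$ is a finite linear combination of restrictions of coordinate functionals of $\ov{L}$. The coordinate map $L \rt P$ of a basis element of degree $j \geq 1$ has degree $-j$. Multiplying it by $x_1^{j-1}$ gives a map of degree $-1$ which induces the same functional on $\ov{L}$. This proves 2.

For characteristic zero we restate the assertions as conditions on ranks. Set $\Phi_j = \Hom_P(A,P)_j$. Consider the evaluation maps
\[
\Phi_0 \rt P_0 = k \ \ (\varphi \mapsto \varphi(1)), \qquad \Phi_{-1} \rt \Hom_k(V,k), \qquad \Phi_{-1} \rt \Hom_k(\ov{A},k).
\]
Assertion 1 holds if and only if the first two maps are onto. Indeed, suppose $\varphi_0 \in \Phi_0$ satisfies $\varphi_0(1) = 1$ and $\varphi_j \in \Phi_{-1}$ satisfy $\varphi_j(u_i) = \delta_{ij}$. Replace $\varphi_0$ by $\varphi_0 - \sum \varphi_0(u_j)\varphi_j$ and take $\omega = \varphi_0 + \sum u_j\varphi_j$. The converse is clear. Given 1, we have $\dim_k \ov{S} = s$ and $\dim_k \Hom_P(W,P)_{-1} = c$. So assertion 2 holds if and only if the third map has rank at least $c+s$.

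Now let $\chr k = 0$. Choose a finitely generated subring $\Lambda \sub k$ over which, in the coordinates $x_i,u_j$, the cones over $X$, over its components and over the components of their pairwise intersections are defined. Let $A_\Lambda$ be the resulting model of $A$. By generic freeness and \cite[\S 9, in particular 9.7.7]{EGA}, after inverting an element of $\Lambda$ every geometric fiber of $A_\Lambda$ satisfies \ref{setup} and \ref{noether} with the same numerical invariants. In case 2 we may also assume that the fibers of $X$ are smooth along those of $Z$, and that $\ov{A_\Lambda}$ is $\Lambda$-free.

A finite graded presentation of $A_\Lambda$ over $\Lambda[x_1,\ldots,x_d]$ expresses $\Phi_0$ and $\Phi_{-1}$ as kernels of finite matrices over $\Lambda$. After a further localization these kernels are free and commute with all base changes. The three evaluation maps are then given by matrices over $\Lambda$. Their ranks over $k$ are at least their ranks over the algebraic closure of a finite residue field of $\Lambda$. So the case of positive characteristic finishes the proof.
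\end{proof}

\section{The fundamental equations and reduction numbers}

\begin{s}\label{maps}\textbf{Setup:}
Fix $A = W \oplus S$ and $\omega$ as in Theorem \ref{split}, and let $\pi \colon A \rt S$ be the other projection. We regard $W$ as a submodule of both $T$ and $A$. Fix $\ell \in V$. Define $P$-linear maps
\[
\beta = \pi\rho \colon Q \rt S, \qquad U \colon S \rt S, \qquad \kappa \colon S \rt W,
\]
by $U(a) = \pi(\ell a)$ and $\kappa(a) = \omega(\ell a)$. Thus $\ell a = U(a) + \kappa(a)$. The map $\beta$ has degree zero, while $U$ and $\kappa$ have degree one. Let $Y$ be a variable of degree one. All maps are extended $Y$-linearly to polynomials in $Y$.

For $a \in S[Y]$ and $g \in Q[Y]$ set
\begin{equation}\label{defF}
F(a,g) = \big( g - \omega\rho(g) - \kappa(a) \big)\big|_{Y = \ell} \ \in T .
\end{equation}
\end{s}

\begin{lemma}\label{inIX}
If $(Y-U)a = \beta(g)$, then $F(a,g) \in I_X$.
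\end{lemma}
\begin{proof}
The image of $g - \omega\rho(g) - \kappa(a)$ in $A[Y]$ is
\[
\beta(g) - \kappa(a) = Ya - U(a) - \kappa(a) = (Y-\ell)a .
\]
It vanishes at $Y = \ell$.
\end{proof}

\begin{s}\label{CH}\textbf{Characteristic polynomials:}
Let $G$ be an endomorphism of $S$ of degree one. Let
\[
\Delta_G = Y^s + \delta_1Y^{s-1} + \cdots + \delta_s
\]
be its characteristic polynomial over the fraction field of $P$. As $S$ is finite, the eigenvalues of $G$ are integral over $P$. As $P$ is normal, $\delta_i \in P$. Computing in a basis of homogeneous elements of $S$ shows that $\delta_i \in P_i$. Since $S$ is torsion-free, $\Delta_G(G) = 0$ on $S$. The adjugate of $Y-G$ is
\[
G^\sharp = \sum_{i=0}^{s-1} Y^i \big( G^{s-1-i} + \delta_1G^{s-2-i} + \cdots + \delta_{s-1-i} \big).
\]
So it is an endomorphism of $S[Y]$ of degree $s-1$, and $(Y-G)G^\sharp = \Delta_G$. If $s = 0$ then $\Delta_G = 1$ and $G^\sharp = 0$.
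\end{s}

\begin{s}\label{fund}\textbf{The fundamental equations:}
Let $\theta \colon S \rt Q$ be a $P$-linear map of degree one and let $q \in T_2$. Put $G = U + \beta\theta$ and
\begin{equation}\label{pair}
a_{\theta,q} = G^\sharp\beta(q), \qquad g_{\theta,q} = \Delta_G\, q + \theta(a_{\theta,q}).
\end{equation}
These are homogeneous of degrees $s+1$ and $s+2$. Furthermore
\[
(Y-U)a_{\theta,q} = (Y-G)a_{\theta,q} + \beta\theta(a_{\theta,q}) = \beta(g_{\theta,q}).
\]
By Lemma \ref{inIX} we get
\begin{equation}\label{eqn}
F(a_{\theta,q},g_{\theta,q}) \in (I_X)_{s+2}.
\end{equation}
\end{s}

In this section we only use $\theta = 0$.

\begin{proposition}\label{power}
In any characteristic, $\ell^{s}T_2 \sub I_X + J$ for every $\ell \in T_1$.
\end{proposition}
\begin{proof}
We may assume $\ell \in V$. Let $q \in T_2$ and set $a = a_{0,q}$. Then
\[
F(a,g_{0,q}) = \Delta_U(\ell)\big(q - \omega\rho(q)\big) - \kappa(a)|_{Y=\ell}.
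\]
We have $\Delta_U(\ell) \equiv \ell^s$ modulo $J$, and $\omega\rho(q) \in W_2 \sub J$. For $i < s$ the coefficient of $Y^i$ in $\kappa(a)$ lies in $W_{s+2-i} \sub J$. So $F(a,g_{0,q}) \equiv \ell^sq$ modulo $J$. Now use (\ref{eqn}).
\end{proof}

\begin{theorem}\label{red}
(With hypothesis as in \ref{setup}.) Assume $\chr k = 0$ or $\chr k \geq e-c$. Then $r_J(A) \leq e-c$ for every ideal $J$ generated by a linear system of parameters of $A$.
\end{theorem}
\begin{proof}
The hypothesis says that $s!$ is invertible in $k$. So the powers $\ell^s$ with $\ell \in T_1$ span $T_s$. By Proposition \ref{power} we get $T_{s+2} \sub I_X + J$. Thus $r_J(A) \leq s+1$.
\end{proof}

\begin{corollary}\label{finite}
(With hypothesis as in \ref{red}.) Let $\Gamma \sub \PP^N$ be a linear space such that $X \cap \Gamma$ is finite. Then the ideal sheaf of the scheme $X \cap \Gamma$ is $(e-c+1)$-regular.
\end{corollary}
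\begin{proof}
We have $\dim \Gamma \leq c$. If $\dim \Gamma < c$, the projection from $\Gamma$ maps $X \setminus \Gamma$ to a space of dimension at least $n$, so its general fiber is finite or empty. Hence we can enlarge $\Gamma$ to a space $\Pi$ as in \ref{sections}. By Theorem \ref{red} we have $A_{j+1} = \m_1 A_j$ for $j \geq e-c$, where $\m_1$ is the span of $x_1,\ldots,x_d$. So the increasing images of the $A_j$ in $\ov{A}$ are constant from $j = e-c$ on, and therefore equal to $\ov{A}$. Thus $Z$ imposes independent conditions on forms of degree $e-c$. The same then holds for its subscheme $X \cap \Gamma$.
\end{proof}

\begin{corollary}\label{lines}
In any characteristic, $X$ is the common zero set of $(I_X)_{e-c+1}$. A line not contained in $X$ meets $X$ in a scheme of length at most $e-c+1$.
\end{corollary}
\begin{proof}
Let $y \notin X$. The linear forms vanishing at $y$ have no common zero on $X$. So $d$ general ones form a system of parameters of $A$. Choose $\ell \in T_1$ with $\ell(y) \neq 0$. By Proposition \ref{power} some form in $(I_X)_{s+2}$ is congruent to $\ell^{s+2}$ modulo $J$, and it does not vanish at $y$. This proves the first assertion. A line not contained in $X$ is therefore not contained in some hypersurface of degree $e-c+1$ through $X$. This gives the second.
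\end{proof}

Theorem \ref{red} also applies to blowup algebras.

\begin{corollary}
Let $I$ be an ideal in a Noetherian local ring with algebraically closed residue field of characteristic zero. Suppose the fiber cone of $I$ is a domain. Let $f_0(I)$ and $l(I)$ be its multiplicity and dimension, and let $\mu(I)$ be the minimal number of generators of $I$. Then every minimal reduction of $I$ has reduction number at most $f_0(I) - \mu(I) + l(I)$.
\end{corollary}
\begin{proof}
By Nakayama's lemma reduction numbers can be computed in the fiber cone. If it is a polynomial ring there is nothing to prove. Otherwise it has dimension at least two and codimension $\mu(I) - l(I) \geq 1$, and Theorem \ref{red} applies.
\end{proof}

\section{A lemma on pencils}

We now determine what the pairs (\ref{pair}) span over a field when $\theta$ varies.

\begin{lemma}\label{pencil}
Let $H$ and $E$ be finite-dimensional $k$-vector spaces with $\dim H = s$. Let $U \colon H \rt H$ and $\beta \colon E \rt H$ be linear maps such that $H = \sum_{i \geq 0} U^i\beta(E)$. Set
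\[
\Kc = \{ (a,g) \in H[Y] \oplus E[Y] \mid \deg a \leq s-1, \ \deg g \leq s, \ (Y-U)a = \beta(g) \}.
\]
Then $\Kc$ is spanned over $k$ by the pairs
\[
a = \adj(Y-U-\beta\theta)\,\beta(q), \qquad g = \det(Y-U-\beta\theta)\,q + \theta(a),
\]
where $\theta \in \Hom_k(H,E)$ and $q \in E$.
\end{lemma}
\begin{proof}
The case $s = 0$ is clear, so let $s \geq 1$. On $\PP^1$ with coordinates $(Y:t)$ consider
\[
\psi \colon (H \oplus E) \otimes \Oc(-1) \xar H \otimes \Oc, \qquad \psi(a,g) = (Y-tU)a - t\beta(g).
\]
This map is onto at $t = 0$. A nonzero functional on $H$ killing its image at another point would be an eigenvector of the transpose of $U$ vanishing on $\beta(E)$. It would then vanish on $H$. So $\psi$ is onto everywhere. Let $\mathcal{N}$ be its kernel. Homogenizing both entries to degree $s$ embeds $\Kc$ in $H^0(\mathcal{N}(s+1))$.

The Buchsbaum-Rim complex of a surjection of vector bundles is exact \cite[A2.6]{Ei}. So we have an exact sequence
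\[
\textstyle \bigwedge^{s+2}(H \oplus E) \otimes H^* \otimes \Oc(-s-2) \xar \bigwedge^{s+1}(H \oplus E) \otimes \Oc(-s-1) \xrightarrow{\ \gamma\ } \mathcal{N} \xar 0,
\]
where $\gamma$ is given by Cramer's rule:
\[
\gamma(v_0 \wedge \cdots \wedge v_s) = \sum_{i=0}^{s} (-1)^i \det\big(\psi v_0,\ldots,\widehat{\psi v_i},\ldots,\psi v_s\big)\, v_i .
\]
The sheaf $(\ker \gamma)(s+1)$ is a quotient of a sum of copies of $\Oc(-1)$, so its $H^1$ is zero. Therefore $\gamma$ maps $\bigwedge^{s+1}(H \oplus E)$ onto $H^0(\mathcal{N}(s+1))$.

Let $h_1,\ldots,h_s$ be the basis of $H$ in which determinants are computed. Take $v_0 = (0,q)$ and $v_i = (h_i,\theta h_i)$ for $i \geq 1$. At $t = 1$ we have $\psi v_0 = -\beta(q)$ and $\psi v_i = (Y-U-\beta\theta)h_i$. So $\gamma(v_0 \wedge \cdots \wedge v_s)$ is the pair in the statement.

It remains to see that these wedges span $\bigwedge^{s+1}(H \oplus E)$. The vectors $q,\theta h_1,\ldots,\theta h_s$ are arbitrary elements of $E$. By multilinearity the span contains each wedge $q \wedge w_1 \wedge \cdots \wedge w_s$ in which every $w_i$ is either $h_i$ or an element of $E$. Since $\bigwedge^{s+1}H = 0$, such wedges span the whole space.
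\end{proof}

\section{Lifting equations from linear sections}

\begin{s}\label{setuplift}\textbf{Setup:}
In this section $\Pi$ is admissible and the notation is as in \ref{sections}. Let $\mathcal{L}$ be the image of $(I_X)_{s+2}$ in $\ov{T} = k[u]$. Thus $\mathcal{L} \sub I_Z \cap k[u]_{\leq s+2}$ consists of those equations of $Z$ which lift to $X$ in degree $s+2$. For $\ell \in V$ set
\[
E_\ell = \sum_{i=0}^{s} \ell^i\, k[u]_{\leq 1} \ \sub \ E'_\ell = \sum_{i=0}^{s} \ell^i\, k[u]_{\leq 2}.
\]
\end{s}

\begin{proposition}\label{key}
Let $k$ have any characteristic and let $\ell \in V$ generate the $k$-algebra $\ov{A}$. Then
\begin{enumerate}[\rm 1.]
\item
$E_\ell$ maps onto $\ov{A}$.
\item
$E'_\ell \cap I_Z \sub \mathcal{L}$.
\item
$\mathcal{L}$ generates the ideal $I_Z$ of $k[u]$.
\end{enumerate}
\end{proposition}
\begin{proof}
Use the maps of \ref{maps} for this $\ell$. We have $\ov{A} = \ov{W} \oplus \ov{S}$ with $\dim_k \ov{S} = s$.

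1. The subspaces $\sum_{i \leq j} \ell^i\ov{W}$ of $\ov{A}$ increase strictly until they are stable under $\ell$. At that point they contain $k[\ell] = \ov{A}$. The first one has codimension $s$.

2. Set $H' = \sum_i \ov{U}^{\,i}\ov{\beta}(\ov{Q})$. Since $\ell\ov{W} \sub \ov{Q}$, the subspace $\ov{W} \oplus H'$ of $\ov{A}$ is stable under $\ell$. It contains $1$, so $H' = \ov{S}$. Thus Lemma \ref{pencil} applies to $\ov{U}$ and $\ov{\beta} \colon \ov{Q} \rt \ov{S}$. Let $\Kc$ be the space defined there, and let $\ov{F} \colon \Kc \rt k[u]$ be the linear map induced by (\ref{defF}).

\textbf{Claim 1:} $\ov{F}(\Kc) \sub \mathcal{L}$.

The map $T_2 \rt \ov{Q}$ is onto. By Theorem \ref{split}.2, every linear map $\ov{S} \rt \ov{Q}$ is therefore induced by a map $\theta = \sum_j q_j\varphi_j$, with $q_j \in T_2$ and $\varphi_j \colon S \rt P$ of degree $-1$. This $\theta$ has degree one. The module $S$ is a summand of $A$, so it is free at $(x_1-1,x_2,\ldots,x_d)$. Hence $\Delta_G$ and $G^\sharp$ specialize to the determinant and the adjugate of $Y-\ov{G}$. So every pair listed in Lemma \ref{pencil} is the specialization of a pair (\ref{pair}). The claim follows from that lemma and (\ref{eqn}).

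\textbf{Claim 2:} $E'_\ell \cap I_Z \sub \ov{F}(\Kc)$.

Let $f \in E'_\ell \cap I_Z$. Write $f = g(\ell)$ with $g \in \ov{Q}[Y]$ of degree at most $s$. The polynomial $\ov{\rho}(g) \in \ov{A}[Y]$ vanishes at $\ell$. So
\[
\ov{\rho}(g) = (Y-\ell)(w+a)
\]
with $w \in \ov{W}[Y]$ and $a \in \ov{S}[Y]$ of degree at most $s-1$. Replace $g$ by $g - (Y-\ell)w$. This again lies in $\ov{Q}[Y]$, has degree at most $s$, and has value $f$ at $\ell$. Now $\ov{\rho}(g) = (Y-\ell)a$. The two components of this equality read
\[
\ov{\beta}(g) = (Y-\ov{U})a, \qquad \ov{\omega}\,\ov{\rho}(g) = -\ov{\kappa}(a).
\]
The first says that $(a,g) \in \Kc$. The second gives $\ov{F}(a,g) = g(\ell) = f$. This proves Claim 2, and hence assertion 2.

3. Let $\mathfrak{a} \sub I_Z$ be the ideal generated by $\mathcal{L}$. By 1 and 2 we have
\begin{equation}\label{EE}
E'_\ell \sub E_\ell + \mathcal{L}.
\end{equation}
Since $u_jE_\ell \sub E'_\ell$ for all $j$, the space $E_\ell + \mathfrak{a}$ is an ideal. It contains $1$, so it equals $k[u]$. Therefore $I_Z = (E_\ell \cap I_Z) + \mathfrak{a} = \mathfrak{a}$.
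\end{proof}

\begin{theorem}\label{gg}
(With hypothesis as in \ref{setup}.) In any characteristic, $\Ic_X(e-c+1)$ is generated by its global sections at every point of $\PP^N$ which is not a singular point of $X$. In particular, if $X$ is smooth then it is a scheme-theoretic intersection of hypersurfaces of degree $e-c+1$.
\end{theorem}
\begin{proof}
For points outside $X$ this is Corollary \ref{lines}. Let $y$ be a smooth point of $X$ and choose $\Pi$ as in Lemma \ref{bertini}. Then $y$ is a reduced point of $Z$. By Proposition \ref{key}.3 there are $c$ forms in $(I_X)_{s+2}$ whose restrictions to $\Pi$ have independent differentials at $y$. Since $X$ is smooth of codimension $c$ at $y$, these forms generate its ideal there.
\end{proof}

\begin{theorem}\label{lift}
(With hypothesis as in \ref{setup}.) Assume $\chr k = 0$ or $\chr k \geq e-c$. Let the linear forms $x_2,\ldots,x_d$ define an admissible space $\Pi$, for instance a general one. Then
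\[
\reg A/(x_2,\ldots,x_d)A \leq e-c .
\]
In particular every form of degree at least $e-c+1$ on $\Pi$ which vanishes on the scheme $X \cap \Pi$ is the restriction of a form vanishing on $X$.
\end{theorem}
\begin{proof}
Set $C = A/(x_2,\ldots,x_d)A$ and $M = k[u]_{\leq s+2}/\mathcal{L}$. Dehomogenization identifies $C_{s+2}$ with $M$. We first show that $\dim_k M = e$.

For general $\ell \in V$, Proposition \ref{key} and (\ref{EE}) show that $E_\ell$ and $E'_\ell$ have the same image in $M$, and that this image maps isomorphically onto $\ov{A}$. Now let $K = k(t_1,\ldots,t_c)$ be a rational function field and put $\lambda = \sum t_ju_j$. Let $M_1 \sub M_2$ be the $K$-subspaces of $M \otimes_k K$ spanned by the classes of
\[
\lambda^iw \quad (i \leq s,\ w \in k[u]_{\leq 1}), \qquad \text{respectively} \qquad \lambda^iq \quad (i \leq s,\ q \in k[u]_{\leq 2}).
\]
The rank of a matrix over $k[t_1,\ldots,t_c]$ equals the rank of a general specialization. So $M_1 = M_2$, and this space has dimension $e$.

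The derivations $\partial_j = \partial/\partial t_j$ act on $M \otimes_k K$ through $K$. We have
\[
\partial_j(\lambda^iw) = i\lambda^{i-1}u_jw \in M_2 = M_1 .
\]
By the Leibniz rule $M_1$ is stable under all the $\partial_j$. As it contains each $\lambda^iq$, it contains
\[
\partial^\alpha(\lambda^iq) = i!\,u^\alpha q \qquad \text{for } |\alpha| = i \leq s .
\]
Since $s!$ is invertible, these elements span $M \otimes_k K$. Thus $\dim_k M = e$.

The ring $C$ has dimension one and $x_1$ is a parameter on it. For each $j$ there is an exact sequence
\[
0 \xar H^0_{\m}(C)_j \xar C_j \xar \ov{A} \xar H^1_{\m}(C)_j \xar 0 .
\]
By Proposition \ref{key}.1 the middle map is onto for $j \geq s+1$. By Theorem \ref{red} we have $C_{j+1} = x_1C_j$ for $j \geq s+1$. So $\dim_k C_j \leq \dim_k C_{s+2} = e$ for $j \geq s+2$, and the middle map is bijective for these $j$. Thus $H^0_{\m}(C)_j = 0$ for $j \geq s+2$ and $H^1_{\m}(C)_j = 0$ for $j \geq s+1$. This says that $\reg C \leq s+1$. The last assertion of the theorem is the vanishing of $H^0_{\m}(C)_j$ for $j \geq s+2$.
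\end{proof}

\section{Examples}

The bounds are attained by a familiar family of monomial curves.

\begin{example}
Let $c \geq 2$ and $e \geq c+1$. Let $A$ be the subalgebra of $k[y,z]$ generated by the monomials $y^iz^{e-i}$ with $i \in \{0,1,e-c+1,\ldots,e\}$. It is the coordinate ring of a smooth curve $X$ of degree $e$ and codimension $c$.

Take $J = (y^e,z^e)$. A product of $e-c-1$ generators cannot have $y$-degree $e-c$. So $(yz^{e-1})^{e-c} \notin JA$, and $r_J(A) \geq e-c$. A nonzero linear form is regular on $A$, so factoring it out does not change the regularity, which is at least $r_J(A)$. Hence Theorems \ref{red} and \ref{lift} are sharp.

The coordinates with $i \geq e-c+1$ define a line which meets $X$ in length $e-c+1$. This line lies on every hypersurface of degree at most $e-c$ through $X$. So Corollary \ref{lines} and Theorem \ref{gg} are sharp too. Cones over $X$ give examples in all higher dimensions.
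\end{example}

\begin{remark}\label{limits}
The counterexamples to the Eisenbud-Goto conjecture show that two restrictions in our statements are necessary.
\begin{enumerate}[\rm 1.]
\item
Theorem \ref{lift} fails for $d-2$ general linear forms. For a surface $d-2 = 1$, and factoring out one nonzero linear form preserves the regularity of $A$. The surfaces in \cite{HK} have $\reg A > e-c$.
\item
Theorem \ref{gg} fails at singular points. By \cite{MP} there is a nondegenerate homogeneous prime having a minimal generator of degree greater than $e$. Let $X$ be the projective cone over its variety. Then the forms of degree $e-c+1$ do not generate $\Ic_X$ at the vertex.
\end{enumerate}
\end{remark}

\end{document}
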